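\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\allowdisplaybreaks
\newtheorem{assumption}{Assumption}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}

\title{Uniqueness in law for rough fractional differential equations\\
with irregular drift and diffusion coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
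\maketitle

\begin{abstract}
We consider multidimensional differential equations driven by a fractional Brownian motion with Hurst parameter $H\in(1/4,1/2)$. The diffusion coefficient is uniformly elliptic and has H\"older regularity $\gamma$, and the drift is a distribution of regularity $\beta$. We prove weak existence, uniqueness in law and continuity of the law in the coefficients when
\[
\gamma>\frac1{2H}-\frac12,\qquad \beta>\frac12-\frac1{2H}.
\]
The first exponent is half of the one that rough path theory needs to formulate the equation. For $H>1/3$ it allows nowhere differentiable diffusion coefficients. An explicit example shows that continuity of the law fails if either threshold is lowered while the other is kept. With half a derivative more on both coefficients, the solution is strong and pathwise unique. The proofs freeze an expansion of the solution at an earlier time, exploit the Gaussian cancellations in its conditional mean, and insert the resulting estimate into a generalized coupling.
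\end{abstract}

\tableofcontents

\section{Introduction}

The law of a non-degenerate diffusion is determined by its coefficients under much weaker conditions than its trajectories are. This fact, central to the work of Stroock and Varadhan~\cite{SV}, makes it possible to use diffusions as models of motion in very irregular media. Its classical proofs rely on the generator of the process. When the noise has memory, as fractional Brownian motion (fBm) does, there is no generator. If the Hurst parameter is smaller than $1/2$, there is a second difficulty, since the stochastic integral itself seems to require a regular diffusion coefficient. This paper treats both difficulties for the equation
\begin{equation}\label{eq:main}
\mathrm{d}X_t=b(X_t)\dd t+\sigma(X_t)\dd B_t,\qquad X_0=x\in\R^m,\quad t\in[0,1].
\end{equation}
Here $B$ is a $d$-dimensional fBm with $H\in(\frac14,\frac12)$, the matrix $\sigma\in\cC^\gamma$ is uniformly elliptic, and $b\in\cC^\beta$ may be a distribution. The integral is of Stratonovich type.

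For a regular drift, rough path theory gives existence when $\gamma>\frac1H-1$ and uniqueness when $\gamma>\frac1H$~\cite{Lyons,CQ,Davie}. Probabilistic improvements are best understood for additive noise. Catellier and Gubinelli~\cite{CG} obtained strong well-posedness for $\beta>1-\frac1{2H}$. Weak solutions exist for $\beta>\frac12-\frac1{2H}$~\cite{ART,GG}, and Butkovsky and Mytnik~\cite{BM} proved uniqueness in law in that range. We refer to~\cite{BLM,DHL} for recent developments in the additive case.

For multiplicative noise with $H<\frac12$, two lines of research have been pursued. The first keeps $\sigma$ regular. H\"older drifts were treated by Dareiotis and Gerencs\'er~\cite{DG} for $H>\frac13$, and by Catellier and Duboscq~\cite{CD} for $H>\frac14$ and $\beta>\max\{0,\frac32-\frac1{2H}\}$. Dareiotis, Gerencs\'er, L\^e and Ling~\cite{DGLL} reached $\beta>1-\frac1{2H}$ for $H>\frac13$, by a method that needs at least five derivatives of $\sigma$. The second line takes $b=0$ and lowers the regularity of $\sigma$. Following work of Matsuda and Perkowski~\cite{MP} in the Young regime, Matsuda and Mayorcas~\cite{MM} proved pathwise uniqueness for $H\in(\frac13,\frac12]$ and $\gamma>\frac1H-1$. All these works prove uniqueness of trajectories. In the remarks following their main theorem, Matsuda and Mayorcas ask which assumptions on $\sigma$ give uniqueness in law, and what can be said when $b$ and $\sigma$ are both irregular. The second question is also raised in~\cite{DGLL}.

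We address both questions on the whole interval $H\in(\frac14,\frac12)$. First, Theorem~\ref{thm:weak}, our main result, shows that~\eqref{eq:main} is well posed in law when
\[
\gamma>\frac1{2H}-\frac12,\qquad \beta>\frac12-\frac1{2H}.
\]
The drift can therefore be as singular as in~\cite{BM}, while $\sigma$ needs only half of the regularity assumed in~\cite{MM}. Second, Proposition~\ref{prop:example} shows that the stability statement of this theorem becomes false if one of the two inequalities is relaxed and the other is kept. Finally, Theorem~\ref{thm:strong} gives strong well-posedness for the drifts of~\cite{DGLL}, now with an irregular diffusion coefficient and down to $H>\frac14$.

Our starting point is the construction of a Stratonovich integral by Amorino, Puel and Shevchenko~\cite[Lemma 3.10]{APS}, made for the statistical analysis of particle systems with additive noise. They replace the solution by an expansion whose coefficients are frozen at an earlier time $v$. They then use the Mandelbrot--Van Ness representation to integrate out the noise that arrives after $v$, and find that conditional means are much smaller than path regularity suggests. This mechanism builds on L\^e's stochastic sewing lemma~\cite{Le} and its shifted forms~\cite{Ger,MP}, and a first-order frozen expansion is also used in~\cite{MM}. We apply it to each Littlewood--Paley block of the coefficients, with a delay adapted to the frequency and an expansion that includes the iterated integrals of $B$. One finite-dimensional Cameron--Martin shift then makes the conditional mean negligible. In particular, we never differentiate a flow, which is what requires a regular $\sigma$ in~\cite{CD,DGLL}.

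Two further ingredients come from earlier work. The integral of a singular term against $B$ is handled by integration by parts, as in~\cite{DGLL}. Uniqueness is deduced from a generalized coupling, following Kulik and Scheutzow~\cite{KS} and Butkovsky and Mytnik~\cite{BM}. To run this coupling with multiplicative noise, we measure the difference of two solutions in an algebra of controlled paths~\cite{Gub} that carry their own integral against $B$.

Section~\ref{sec:model} gives the assumptions and the notion of solution. Section~\ref{sec:results} states the averaging estimate, the a priori bounds and the well-posedness theorems. Section~\ref{sec:example} contains the example, and Section~\ref{sec:proofs} the proofs. The deterministic estimates and the standard results that we use are collected in the Appendix.

\subsection*{Notations}

We write $Y_{st}=Y_t-Y_s$ and denote the norm of $L^p(\Omega)$ by $\|\cdot\|_p$. Repeated superscripts $i,j$ are summed over $\{1,\dots,d\}$. The letters $\lambda,\Lambda$ denote elements of $\{1,2,4,\dots\}$. The Littlewood--Paley blocks are $\Pi_\lambda$, and $S_\Lambda=\sum_{\lambda\le\Lambda}\Pi_\lambda$. The space $\cC^s$ has norm $\sup_\lambda\lambda^s\|\Pi_\lambda f\|_\infty$. For positive non-integer $s$ it is the usual space of bounded H\"older functions. A bounded function \emph{has frequency $\lambda$} if its Fourier transform is supported in the support of the multiplier of $\Pi_\lambda$. If $MM^\top$ is invertible, we put $M^+=M^\top(MM^\top)^{-1}$.

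\section{Model and Assumptions}\label{sec:model}

A \emph{setup} consists of a filtered probability space satisfying the usual conditions and a two-sided $d$-dimensional Brownian motion $W$, such that $(W_r)_{r\le0}$ is $\cF_0$-measurable and $(W_t)_{t\ge0}$ is an $(\cF_t)$-Brownian motion. The fBm is
\[
B_t=c_H\int_\R\big((t-r)_+^{H-1/2}-(-r)_+^{H-1/2}\big)\dd W_r .
\]
Its canonical lift $\bB$ consists of $B$, $\BB=(B^{ij})$ and $(B^{ijk})$, where $B^{ij}_{st}=\int_s^tB^i_{sr}\dd B^j_r$ and $B^{ijk}_{st}=\int_s^tB^{ij}_{sr}\dd B^k_r$. For $\alpha\in(\frac14,H)$ and an interval $J$, let $\|\bB\|_J$ be the supremum of $|B^w_{st}|^{1/|w|}|t-s|^{-\alpha}$ over $s<t$ in $J$ and words $w$ of length $1$, $2$ or $3$.

It is convenient to treat the drift as one more column of $\sigma=(\sigma_1,\dots,\sigma_d)$. We set
\[
B^0_t=t,\quad \sigma_0=b,\quad H_0=\alpha_0=1,\qquad H_k=H,\quad\alpha_k=\alpha\quad(1\le k\le d).
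\]

\begin{assumption}[Ellipticity]\label{ass:ell}
There is $c_\sigma>0$ such that $\sigma\sigma^\top\ge c_\sigma\mathrm{Id}$ on $\R^m$.
\end{assumption}

\begin{assumption}[Regularity for weak solutions]\label{ass:weak}
We have $\sigma\in\cC^\gamma$ and $b\in\cC^\beta$ with $\gamma>\frac1{2H}-\frac12$ and $\beta>\frac12-\frac1{2H}$.
\end{assumption}

\begin{assumption}[Regularity for strong solutions]\label{ass:strong}
We have $\sigma\in\cC^\gamma$ and $b\in\cC^\beta$ with $\gamma>\frac1{2H}$ and $\beta>1-\frac1{2H}$.
\end{assumption}

The first two assumptions hold everywhere except in Section~\ref{sec:example}. The third is needed only for Theorem~\ref{thm:strong}.

When $H\le\frac13$, a solution may be too irregular for $\int X\dd B$ to be a pathwise rough integral. We therefore include this integral among the unknowns. An \emph{enhanced path} on a compact interval $J$ consists of a continuous path $Y$, a continuous path $Y'=(Y^{(i)})_{i\le d}$, and $d$ continuous additive functions of $(s,t)$, denoted by $\int_s^tY\dd B^k$. We put
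\[
r^Y_{st}=Y_{st}-Y^{(i)}_sB^i_{st},\qquad
Q^{Y,k}_{st}=\int_s^tY\dd B^k-Y_sB^k_{st}-Y^{(i)}_sB^{ik}_{st},
\]
and we require that
\[
[Y]_J:=\sup_{s<t\text{ in }J}\frac{|t-s|^\alpha|Y'_{st}|+|r^Y_{st}|+|t-s|^{-\alpha}|Q^Y_{st}|}{|t-s|^{1/2}}<\infty .
\]
Enhanced paths form a Banach space $\cE(J)$. At the time scale $\delta\in(0,1]$ we use the norm
\[
\|Y\|_{\delta,J}=\sup_J|Y|+\delta^\alpha\sup_J|Y'|+\delta^{1/2}[Y]_J .
\]
Constants, $B_{v\cdot}$ and $\BB_{v\cdot}$ are enhanced by their usual Gubinelli derivatives and rough integrals.

Lemma~\ref{lem:calculus} provides two operations on $\cE(J)$. For a smooth function $g$, the enhanced path $g(Y)$ is characterized by $g(Y)'=\nabla g(Y)Y'$ and
\begin{equation}\label{eq:chain}
Q^{g(Y),k}_{st}=\nabla g(Y_s)Q^{Y,k}_{st}+\nabla^2g(Y_s)(Y^{(i)}_s,Y^{(j)}_s)B^{ijk}_{st}+o(|t-s|),
\end{equation}
uniformly in $s,t$. This defines products in particular. For $0\le k\le d$, the integral $I=\int_a^\cdot Z\dd B^k$ is enhanced by
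\begin{equation}\label{eq:parts}
I^{(j)}=Z\one_{\{j=k\}},\qquad \int_s^tI\dd B^j=I_tB^j_{st}-\int_s^tB^j_{sr}Z_r\dd B^k_r .
\end{equation}
Integrals against $B^0$ are Riemann integrals.

Finally, given a further path $Y''=(Y^{(ij)})$ and $\theta>0$, we set
\[
\rho_\theta(Y;J)=\sup_{s<t\text{ in }J}\frac{|r^Y_{st}-Y^{(ij)}_sB^{ij}_{st}|+|t-s|^{-\alpha}\max_k|Q^{Y,k}_{st}-Y^{(ij)}_sB^{ijk}_{st}|}{|t-s|^{\theta+\alpha}} .
\]
By convention $Y''=0$ when $\theta<H$. When $\theta\ge H$ and $X'=\sigma(X)$, we take $X^{(ij)}=(\nabla\sigma_j\,\sigma_i)(X)$. This second case will only occur with $\gamma>1$. We omit $J$ when $J=[0,1]$, and we put
\[
\theta_0=\frac{1-H}2 .
\]

\begin{definition}\label{def:sol}
A weak solution of~\eqref{eq:main} is a setup together with an adapted enhanced path $X$ on $[0,1]$, with $X'=\sigma(X)$, such that:
\begin{enumerate}[label=\alph*)]
\item for every $\alpha\in(\frac14,H)$, almost surely $\rho_{\theta_0}(X)<\infty$;
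\item as $\Lambda\to\infty$, the path $x+\sum_{k=0}^d\int_0^\cdot S_\Lambda\sigma_k(X)\dd B^k$ and its integrals against $B$ converge to $X$ and its integrals against $B$, uniformly on $[0,1]$ in probability.
\end{enumerate}
\end{definition}

Condition b) is the customary definition by mollification, which goes back to Bass and Chen~\cite{BC}. An a priori condition such as a) is also customary for distributional coefficients, and the exponent $\theta_0+H=\frac{1+H}2$ is the one used in~\cite{BM}. For $H>\frac13$, condition a) says that $X_{st}-\sigma(X_s)B_{st}$ has every order below $\frac{1+H}2$ and that $\int X\dd B$ is the usual rough integral. For smooth coefficients, the classical rough solution is a weak solution, see Appendix~\ref{app:standard}.

\section{Main results}\label{sec:results}

We first fix the parameters. Let $\vartheta=\theta_0$ when working under Assumption~\ref{ass:weak}, and $\vartheta=\frac12$ under Assumption~\ref{ass:strong}. After lowering the exponents, we may suppose that
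\[
\gamma=\frac\vartheta H+\kappa\in(0,1)\cup(1,2),\qquad\beta=\gamma+1-\frac1H,\qquad 0<\kappa<\frac14 .
\]
The assumptions on the two coefficients then take the same form:
\begin{equation}\label{eq:blocks}
\lambda\|\Pi_\lambda\sigma_k\|_\infty+\|\nabla\Pi_\lambda\sigma_k\|_\infty\le c\,\lambda^{(H_k-\vartheta)/H-\kappa},\qquad0\le k\le d .
\end{equation}
We set $\alpha=(1-\eps)H$ and $p=8/\eps$, where $\eps>0$ is so small that
\[
40\eps\le\kappa,\qquad\alpha>\tfrac14,\qquad\gamma\alpha\ge\vartheta,\qquad\theta_0+\eps\le\tfrac12,\qquad\theta_0+\eps\le\alpha\ \text{ if }H>\tfrac13 .
\]
Constants $c$ may depend on these parameters, on the dimensions, on $c_\sigma$, on the norms of the coefficients, and on the localization level $K$ introduced below. They do not depend on frequencies, time intervals or stopping times.

\subsection{Averaging along enhanced paths}

To control both the past of the noise and its conditional future, we use the c\`adl\`ag martingale
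\[
\Gamma_t=\E\big[(1+\|\bB\|_{[0,1]})^q\,\big|\,\cF_t\big],\qquad\Gamma^*=\sup_{t\le1}\Gamma_t .
\]
Here $q$ is a sufficiently large number depending on $p$. We have $\|\bB\|_{[0,t]}\le\Gamma_t$, and Doob's inequality gives $\P(\Gamma^*>K)\le\E[\Gamma_0]/K$.

Let $0\le a<a+T\le1$, let $\tau\le1$ be a stopping time, and put $J=[a,(a+T)\wedge\tau]$. Norms over such an interval are taken to be zero on $\{\tau\le a\}$. Let $X$ be an adapted enhanced path with an adapted $X''$, and let $\theta\in\{\theta_0,\frac12\}$ and $K\ge1$. We call $X$ \emph{$(\theta,K)$-regular on $J$} if, on $\{\tau>a\}$, we have $\Gamma\le K$ on $[a,\tau)$ and, for $s,t\in J$,
\begin{gather*}
|X'_s|+|X''_s|\le K,\qquad X'_s(X'_s)^\top\ge K^{-1}\mathrm{Id},\qquad\rho_\theta(X;J)\le K,\\
|X^{(j)}_{st}-X^{(ij)}_sB^i_{st}|\le K|t-s|^\theta,\qquad|X''_{st}|\le K|t-s|^{\theta-\alpha}\qquad(s<t).
\end{gather*}
The following estimate is the main tool of the paper. It does not require $X$ to solve an equation.

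\begin{proposition}\label{prop:avg}
Let $X$ be $(\theta,K)$-regular on $J$, let $Z$ be a real adapted enhanced path, and let $f$ have frequency $\lambda$. For $0\le k\le d$, put $I=\int_a^\cdot f(X)Z\dd B^k$.
\begin{enumerate}[label=\roman*)]
\item With $z_\lambda=T\lambda^{(1-2\theta)/H}$,
\[
\big\|\|I\|_{T,J}\big\|_p\le c\,\lambda^{(\theta-H_k)/H+15\eps}\,(z_\lambda^{1/4}+z_\lambda)\,\|f\|_\infty\,\big\|\|Z\|_{T,J}\big\|_p .
\]
\item Suppose that $Z=1$, $\theta=\theta_0$ and $\eta\in\{\theta_0+\eps,\frac12\}$. If $\eta\ge H$, set $I^{(ij)}=\nabla f(X)X^{(i)}\one_{\{j=k\}}$. Then
\[
\|\rho_\eta(I;J)\|_p\le c\,\lambda^{1+(\eta-H_k)/H+15\eps}\,\|f\|_\infty .
\]
\end{enumerate}
\end{proposition}

We prove it in Section~\ref{sec:proof-avg}.

\subsection{A priori bounds and compactness}

The coupling will add a bounded drift to the equation, so we allow for one here. By a \emph{weak solution with control $u$} we mean that $u$ is progressively measurable, that $|u|\le1$, and that $x$ is replaced by $x+\int_0^\cdot u\dd t$ in Definition~\ref{def:sol}. We write
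\[
I^\lambda=\sum_{k=0}^d\int_0^\cdot\Pi_\lambda\sigma_k(X)\dd B^k .
\]

\begin{proposition}\label{prop:apriori}
Let $X$ be a weak solution with control $u$. Then almost surely
\begin{equation}\label{eq:series}
X=x+\int_0^\cdot u\dd t+\sum_\lambda I^\lambda,
\end{equation}
with absolute convergence in $\cE([0,1])$. Moreover,
\[
\P\big(\rho_{\theta_0+\eps}(X)+\rho_\vartheta(X)>R\big)\xrightarrow[R\to\infty]{}0,\qquad
\sum_{\lambda>\Lambda}\|I^\lambda\|_{1,[0,1]}\xrightarrow[\Lambda\to\infty]{\P}0 .
\]
Both limits are uniform over all solutions, all controls, and all coefficients that satisfy the assumptions with given constants.
\end{proposition}

We say that $(b^n,\sigma^n)$ \emph{converges boundedly} to $(b,\sigma)$ if the sequence is bounded in $\cC^\beta\times\cC^\gamma$, has a common ellipticity constant, and converges in $\cC^{\beta-1}\times\cC^{\gamma-1}$. After discarding finitely many terms, this covers the usual mollifications and in particular $(S_\Lambda b,S_\Lambda\sigma)$.

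\begin{proposition}\label{prop:compact}
Suppose that $(b^n,\sigma^n)$ converges boundedly to $(b,\sigma)$, and let $X^n$ be corresponding weak solutions started at $x$. Then the laws of $(X^n,B)$ are tight on $C([0,1])$. Every limit point is the law of $(X,B)$ for some weak solution $X$ of~\eqref{eq:main}.
\end{proposition}

Both propositions are proved in Section~\ref{sec:proof-apriori}.

\subsection{Weak well-posedness}

Let $X^\Lambda$ be the classical rough solution with coefficients $(S_\Lambda b,S_\Lambda\sigma)$ started at $x$. The law of $(X^\Lambda,B)$ is the same on every setup. The next result, proved in Section~\ref{sec:proof-coupling}, compares it with an arbitrary weak solution.

\begin{proposition}\label{prop:coupling}
Let $X$ be a weak solution of~\eqref{eq:main}. On the same setup there are continuous processes $(Y^\Lambda,\widetilde B^\Lambda)$ which converge to $(X,B)$ uniformly in probability and satisfy, for large $\Lambda$,
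\[
\big\|\mathrm{Law}(Y^\Lambda,\widetilde B^\Lambda)-\mathrm{Law}(X^\Lambda,B)\big\|_{\mathrm{TV}}\le c\,\Lambda^{-\kappa/4}.
\]
\end{proposition}

These results together give the main theorem.

\begin{theorem}\label{thm:weak}
Let $H\in(\frac14,\frac12)$ and $x\in\R^m$. Under Assumptions~\ref{ass:ell} and~\ref{ass:weak}:
\begin{enumerate}[label=\roman*)]
\item equation~\eqref{eq:main} has a weak solution;
\item the law of $(X,B)$ is the same for all weak solutions;
\item if $(b^n,\sigma^n)$ converges boundedly to $(b,\sigma)$, the corresponding laws converge weakly on $C([0,1])$.
\end{enumerate}
\end{theorem}

\begin{proof}
Applying Proposition~\ref{prop:compact} to $X^\Lambda$ gives i). By Proposition~\ref{prop:coupling}, the law of $(X,B)$ for any weak solution is the weak limit of the laws of $(X^\Lambda,B)$, which gives ii). Statement iii) follows from ii) and Proposition~\ref{prop:compact}.
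\end{proof}

By iii), the classical solutions of the mollified equations converge in law, and the limit does not depend on the mollifier. This consequence does not refer to Definition~\ref{def:sol}.

\subsection{Strong solutions with distributional drift}

With half a derivative more, the comparison with $X^\Lambda$ works without any control.

\begin{theorem}\label{thm:strong}
Let $H\in(\frac14,\frac12)$. Under Assumptions~\ref{ass:ell} and~\ref{ass:strong}, every setup carries exactly one solution $X$ of~\eqref{eq:main}, up to indistinguishability. It is adapted to the augmented filtration of $B$, and the variables $\Lambda\sup_{[0,1]}|X-X^\Lambda|$ are bounded in probability.
\end{theorem}

The proof is in Section~\ref{sec:proof-strong}.

\section{An example}\label{sec:example}

The two thresholds in Assumption~\ref{ass:weak} add up to zero. The following example shows what happens when $\beta+\gamma<0$: oscillations of $b$ and $\sigma$ can resonate and create a drift.

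\begin{proposition}\label{prop:example}
Let $m=d=2$, $0<\gamma<\frac1{2H}$ and $\beta<-\gamma$. There are smooth coefficients $(b^n,\sigma^n)$ converging to $(0,\mathrm{Id})$ in $\cC^\beta\times\cC^\gamma$ such that the solutions started at $0$ converge in $L^2(\Omega)$ to $B_t+(0,t/2)$, for every $t\in[0,1]$.
\end{proposition}

\begin{proof}
Choose $g$ with $\gamma<g<\min\{-\beta,\frac1{2H}\}$. For $n$ so large that $a_n=n^{-g}\le\frac12$, set
\[
\sigma^n(y)=\mathrm{diag}\big((1+a_n\cos ny_1)^{-1},1\big),\qquad b^n(y)=(0,a_n^{-1}\cos ny_1).
\]
Then $\|\sigma^n-\mathrm{Id}\|_{\cC^\gamma}\le cn^{\gamma-g}$ and $\|b^n\|_{\cC^\beta}\le cn^{g+\beta}$. Let $(X^1,X^2)$ be the solution, and put $\phi_n(y)=y+a_n\sin y$. The chain rule gives $\phi_n(nX^1)=nB^1$, so that $|X^1-B^1|\le1/n$.

The functions $\cos\circ\,\phi_n^{-1}$ are $2\pi$-periodic and bounded in $C^2$, so the sums of the absolute values of their Fourier coefficients are bounded in $n$. Their means are
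\[
\frac1{2\pi}\int_0^{2\pi}(1+a_n\cos y)\cos y\dd y=\frac{a_n}2 .
\]
For every integer $l\ne0$,
\[
\E\Big|\int_0^te^{\mathrm{i}lnB^1_s}\dd s\Big|^2=\int_0^t\!\!\int_0^te^{-l^2n^2|s-s'|^{2H}/2}\dd s\dd s'\le c\,n^{-1/H}.
\]
Summing the Fourier series gives $\|X^2_t-B^2_t-t/2\|_2\le cn^{g-1/(2H)}\to0$.
\end{proof}

Thus Theorem~\ref{thm:weak}\,iii) fails if either threshold is lowered while the other is kept. The example concerns stability only. We make no claim about the endpoints, or about lowering one exponent at the price of raising the other.

\section{Proof of the main results}\label{sec:proofs}

\subsection{Proof of the averaging estimate}\label{sec:proof-avg}

Throughout this subsection $X$ is $(\theta,K)$-regular on $J$, and $f$ has frequency $\lambda$ with $\|f\|_\infty=1$. We associate with $\lambda$ the time scale $\ell=\lambda^{-(1-\eps)/H}$ and put $L=\lambda\ell^\alpha$. Then
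\begin{equation}\label{eq:scales}
\lambda\ell^H=\lambda^\eps,\qquad1\le L\le\lambda^{2\eps},\qquad\ell^{-1}\le\lambda^{1/H}\le\lambda^4,\qquad\ell^{\alpha_k}\le\lambda^{-H_k/H+4\eps}.
\end{equation}
For a real enhanced path $V$, the version of $f(X)V$ frozen at time $v$ is
\[
P^v_r=\Big(f(X_v+X'_vB_{vr})+\nabla f(X_v+X'_vB_{vr})X''_v\BB_{vr}\Big)(V_v+V'_vB_{vr}).
\]
We integrate it after a delay $\ell$, and set
\[
M_v=\int_{v+\ell}^{v+2\ell}P^v\dd B^k .
\]
The first lemma is deterministic.

\begin{lemma}\label{lem:freeze}
If $\delta\le\ell$ and $J'\subset J$ has left endpoint $v$ and length at most $2\delta$, then
\begin{equation}\label{eq:short}
\|f(X)\|_{\delta,J'}\le cL^3,\qquad\Big\|\int_v^\cdot f(X)V\dd B^k\Big\|_{\delta,J'}\le cL^3\delta^{\alpha_k}\|V\|_{\delta,J'} .
\end{equation}
If $J'=[v,v+2\ell]\subset J$, then
\begin{equation}\label{eq:freeze}
\Big|\int_{v+\ell}^{v+2\ell}f(X)V\dd B^k-M_v\Big|\le cL^5\ell^{\alpha_k}\big(\ell^\theta\|V\|_{\ell,J'}+\ell^{1/2}[V]_{J'}\big).
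\end{equation}
\end{lemma}

\begin{proof}
All norms are taken on $J'$. The enhanced path $E=X-X_v-X'_vB_{v\cdot}-X''_v\BB_{v\cdot}$ satisfies $E_v=0$ and $E'_v=0$. Writing $X''_v=X''_s-X''_{vs}$ and using regularity, we obtain
\[
|t-s|^\alpha|E'_{st}|+|r^E_{st}|+|t-s|^{-\alpha}|Q^E_{st}|\le c\big(|t-s|^{\theta+\alpha}+\delta^{\theta-\alpha}|t-s|^{2\alpha}\big).
\]
Both $\theta+\alpha$ and $2\alpha$ exceed $\frac12$. Hence
\begin{equation}\label{eq:local}
\|E\|_\delta\le c\delta^{\theta+\alpha},\qquad\|B_{v\cdot}\|_\delta\le c\delta^\alpha,\qquad\|\BB_{v\cdot}\|_\delta\le c\delta^{2\alpha}.
\end{equation}
Define
\[
\hat f(y)=f(X_v+\ell^\alpha y),\qquad A=\ell^{-\alpha}X'_vB_{v\cdot},\qquad U=\ell^{-\alpha}X''_v\BB_{v\cdot},\qquad\hat E=\ell^{-\alpha}E .
\]
Then $f(X)=\hat f(A+U+\hat E)$, and $\|\hat f\|_{C^n_b}\le c_nL^n$ by~\ref{F:bernstein}. Lemma~\ref{lem:calculus} gives~\eqref{eq:short}.

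Now take $\delta=\ell$, so that $\|U\|_\ell\le c\ell^\alpha$ and $\|\hat E\|_\ell\le c\ell^\theta$. Taylor's formula reads
\[
f(X)-\hat f(A)-\nabla\hat f(A)U=\nabla\hat f(A)\hat E+\int_0^1(1-w)\nabla^2\hat f\big(A+w(U+\hat E)\big)(U+\hat E)^{\otimes2}\dd w .
\]
Since $2\alpha>\theta$, the right-hand side has norm at most $cL^5\ell^\theta$. Moreover,
\[
\|\hat f(A)+\nabla\hat f(A)U\|_\ell\le cL^4,\qquad\|V-V_v-V'_vB_{v\cdot}\|_\ell\le c\ell^{1/2}[V].
\]
The product estimate gives $\|f(X)V-P^v\|_\ell\le cL^5(\ell^\theta\|V\|_\ell+\ell^{1/2}[V])$. Integrating by Lemma~\ref{lem:calculus}\,ii) proves~\eqref{eq:freeze}.
\end{proof}

The second lemma contains the Gaussian cancellation.

\begin{lemma}\label{lem:gauss}
Let $V$ be adapted and $\lambda\ge2$, and let $v$ be deterministic with $a\le v\le a+T-2\ell$. On $\{v<\tau\}$,
\[
\E\big[|M_v|^p\,\big|\,\cF_v\big]^{1/p}+\ell^{-1}\big|\E[M_v\,|\,\cF_v]\big|\le cL^4\ell^{\alpha_k}\big(|V_v|+\ell^\alpha|V'_v|\big).
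\]
\end{lemma}

\begin{proof}
Put $\nu=|V_v|+\ell^\alpha|V'_v|$. We write $C_\bB$ for quantities bounded by a constant times a fixed power of $1+\|\bB\|_{[0,1]}$. If $q$ is large enough, their conditional $p$-th moments are bounded by $c$ on $\{v<\tau\}$, because $\Gamma_v\le K$ there. Lemma~\ref{lem:calculus} gives $|M_v|\le C_\bB L^4\ell^{\alpha_k}\nu$, which proves the moment bound.

To treat the conditional mean, define
\[
\psi(v+\ell y)=c'\ell^{-1/2}\big(y^{1/2-H}-(y-1)_+^{1/2-H}\big)\quad\text{for }y\in[0,2],
\]
and $\psi=0$ elsewhere. Its $L^2$ norm does not depend on $\ell$ or $v$. The integral $\int_0^y(y-r)^{H-1/2}r^{1/2-H}\dd r$ is a constant multiple of $y$. We can therefore choose $c'$, depending only on $H$, such that
\[
c_H\int_v^r(r-s)^{H-1/2}\psi(s)\dd s=\ell^H\min\Big\{\frac{r-v}\ell,1\Big\},\qquad r\in[v,v+2\ell].
\]
For $\xi\in\R^d$, replace $W$ by $W+\xi\int_0^\cdot\psi$. Using in~\ref{F:lift} partitions that contain $v$, $v+\ell$ and $v+2\ell$, we see that the lift of $B$ on $[v+\ell,v+2\ell]$ is unchanged. For $r$ in this interval, $B_{vr}$ and $\BB_{vr}$ become
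\[
B_{vr}+\ell^H\xi\qquad\text{and}\qquad\BB_{vr}+\ell^H\big(\bar B\otimes\xi+\xi\otimes(B_{vr}-\bar B)\big)+\tfrac12\ell^{2H}\xi\otimes\xi,
\]
where $\bar B=\ell^{-1}\int_v^{v+\ell}B_{vs}\dd s$. Let $M^\xi_v$ be the result of these substitutions in $M_v$.

Let $G=\int\psi\dd W$, a Gaussian vector independent of $\cF_v$. Fix a smooth probability density $\chi$ supported in the unit ball, and put
\[
\pi(\xi)=\chi(\xi)\exp\big(-\xi\cdot G-\tfrac12|\xi|^2\|\psi\|_{L^2}^2\big).
\]
Each derivative of $\pi$ is bounded by a constant times $e^{2|G|}$. We apply the Cameron--Martin formula conditionally on $\cF_v$ for each $\xi$, and integrate against $\chi$. This yields
\begin{equation}\label{eq:CM}
\E[M_v\,|\,\cF_v]=\E\Big[\int\pi(\xi)M_v^\xi\dd\xi\,\Big|\,\cF_v\Big].
\end{equation}
Outside the arguments of $f$ and $\nabla f$, the integrand of $M^\xi_v$ is a polynomial in $\xi$ of degree at most three. The integral against $B^k$ is pathwise, linear and continuous. Thus $\int\pi(\xi)M^\xi_v\dd\xi$ is a finite sum of terms $\int_{v+\ell}^{v+2\ell}F(A)D\dd B^k$, where $D$ is an enhanced path with $\|D\|_\ell\le C_\bB\nu$ and
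\[
F(y)=\int\pi(\xi)\,\xi^\mu\,(\partial^{\mu'}\hat f)(y+\ell^{H-\alpha}X'_v\xi)\dd\xi,\qquad|\mu|\le3,\quad|\mu'|\le1 .
\]

Let $N\ge2/\eps$ be a fixed integer. By~\ref{F:bernstein}, $\hat f=\Delta^Ng$ with $\|\nabla^ng\|_\infty\le c_nL^{n-2N}$. The operator $\mathcal L=\sum_{l=1}^m\big((X'_v)^+e_l\cdot\nabla_\xi\big)^2$ has coefficients that are independent of $\xi$ and bounded by $c$, by ellipticity. For every smooth $h$,
\[
\mathcal L\big[h(y+\ell^{H-\alpha}X'_v\xi)\big]=\ell^{2(H-\alpha)}(\Delta h)(y+\ell^{H-\alpha}X'_v\xi).
\]
Moving $\mathcal L^N$ onto $\pi(\xi)\xi^\mu$ by integration by parts and using~\eqref{eq:scales}, we get
\[
\|F\|_{C^3_b}\le ce^{2|G|}L^4(L\ell^{H-\alpha})^{-2N}=ce^{2|G|}L^4\lambda^{-2N\eps}\le ce^{2|G|}L^4\ell .
\]
By Lemma~\ref{lem:calculus}, the random variable on the right of~\eqref{eq:CM} is bounded by $C_\bB e^{2|G|}L^4\ell^{1+\alpha_k}\nu$. The conditional Cauchy--Schwarz inequality completes the proof.
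\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:avg}]
If $T\le\ell$, then $T^{\alpha_k}\le\ell^{\alpha_k}(T/\ell)^{1/4}\le\ell^{\alpha_k-\theta}z_\lambda^{1/4}$, and i) follows from~\eqref{eq:short} with $\delta=T$ and~\eqref{eq:scales}. In Steps 1 to 3 we assume that $T>\ell$, so that $\lambda\ge2$. We put
\[
\varphi(\delta)=(\delta/\ell)^{1/2}+\ell^{\theta-1}\delta .
\]

\emph{Step 1: fixed times.} Let $s<t$ be deterministic points of $[a,a+T]$ such that $\delta=t-s=n\ell$ for an integer $n$. Let $V$ be adapted, and write $\|V\|=\|V\|_{\delta,[s,t\wedge\tau]}$. We claim that
\begin{equation}\label{eq:fixed}
\Big\|\int_{s\wedge\tau}^{t\wedge\tau}f(X)V\dd B^k\Big\|_p\le cL^5\ell^{\alpha_k}\varphi(\delta)\,\big\|\|V\|\big\|_p .
\end{equation}
Set $v_i=s+i\ell$ and $\mu_i=\one_{\{v_i<\tau\}}M_{v_i}$ for $0\le i\le n-2$. We apply~\eqref{eq:freeze} to each block $[v_{i+1},v_{i+2}]$ with $v_{i+2}\le\tau$, noting that $\ell^{1/2}[V]\le n^{-1/2}\|V\|$. The rest of $[s,t\wedge\tau]$ consists of at most two intervals of length at most $\ell$, to which~\eqref{eq:short} applies. At most two indices satisfy $v_i<\tau<v_{i+2}$. Consequently,
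\[
\Big|\int_{s\wedge\tau}^{t\wedge\tau}f(X)V\dd B^k-\sum_i\mu_i\Big|\le cL^5\ell^{\alpha_k}(n\ell^\theta+n^{1/2})\|V\|+2\Big(\sum_i\mu_i^2\Big)^{1/2}.
\]
The variable $\mu_i$ is $\cF_{v_{i+2}}$-measurable. Hence the variables $\mu_i-\E[\mu_i|\cF_{v_i}]$ with $i$ of a given parity are martingale differences. By the inequalities of Burkholder and Minkowski,
\[
\Big\|\sum_i\mu_i\Big\|_p+\Big\|\Big(\sum_i\mu_i^2\Big)^{1/2}\Big\|_p\le cn^{1/2}\max_i\|\mu_i\|_p+n\max_i\big\|\E[\mu_i|\cF_{v_i}]\big\|_p .
\]
Lemma~\ref{lem:gauss} now gives~\eqref{eq:fixed}.

\emph{Step 2: all times.} We use~\eqref{eq:fixed} with $V=Z$ and with $V=\delta^{-\alpha}B^j_{s\cdot}Z$. In both cases $\|V\|\le c\|Z\|_{T,J}$. The grid $a+\ell\mathbb Z$ has at most $\ell^{-2}\le\lambda^8$ pairs of points in $[a,a+T]$, so taking the maximum over these pairs costs a factor $\lambda^{8/p}=\lambda^\eps$. We obtain a random variable $\mathcal N\ge L^3\|Z\|_{T,J}$ such that
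\[
\|\mathcal N\|_p\le c\lambda^{11\eps}\big\|\|Z\|_{T,J}\big\|_p
\]
and, for all grid points $s<t$ in $J$,
\begin{equation}\label{eq:long}
|I_{st}|+|t-s|^{-\alpha}\Big|\int_s^tB_{sr}f(X_r)Z_r\dd B^k_r\Big|\le c\,\mathcal N\ell^{\alpha_k}\varphi(t-s).
\end{equation}
This bound extends to all $s,t\in J$ with $t-s\ge\ell$. Indeed, we cut $[s,t]$ at its first and last grid points, write $B_{sr}=B_{sv}+B_{vr}$ on the piece starting at $v$, and use~\eqref{eq:short} on the two end pieces.

For $k\ge1$ we have $|I'|\le\mathcal N$, while $I'=0$ for $k=0$. Also $\delta^\alpha\le\ell^\alpha\varphi(\delta)$ for $\delta\ge\ell$. Thus~\eqref{eq:parts} and~\eqref{eq:long} give
\begin{equation}\label{eq:long2}
|t-s|^\alpha|I'_{st}|+|r^I_{st}|+|t-s|^{-\alpha}|Q^I_{st}|\le c\,\mathcal N\ell^{\alpha_k}\varphi(t-s),\qquad t-s\ge\ell .
\end{equation}

\emph{Step 3: proof of i).} For $\delta\le T$ we have $\varphi(\delta)\le(\delta/T)^{1/2}\varphi(T)$. By~\eqref{eq:long2}, pairs with $t-s\ge\ell$ contribute at most $c\mathcal N\ell^{\alpha_k}\varphi(T)$ to $T^{1/2}[I]_J$. By~\eqref{eq:short} with $\delta=\ell$, the other pairs contribute at most $c\mathcal N\ell^{\alpha_k}(T/\ell)^{1/2}$. The terms $\sup|I|$ and $T^\alpha\sup|I'|$ are also at most $c\mathcal N\ell^{\alpha_k}\varphi(T)$, by Step 2 and~\eqref{eq:short}. Finally,
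\[
\varphi(T)=\ell^{-\theta}\big((T\ell^{2\theta-1})^{1/2}+T\ell^{2\theta-1}\big)\le2\lambda^{\theta/H}(z_\lambda^{1/4}+z_\lambda).
\]
Together with~\eqref{eq:scales}, this proves i).

\emph{Step 4: proof of ii).} If $T\le\ell$, set $\mathcal N=L^3$. Put $y=(t-s)/\ell$. We show that the numerator in the definition of $\rho_\eta(I;J)$ is at most $c\mathcal N\ell^{\alpha_k}y^{\eta+\alpha}$. For $k\ge1$, the terms containing $\nabla f(X_s)X'_s$ have size at most
\begin{equation}\label{eq:second}
c\lambda|t-s|^{2\alpha}=cL\ell^\alpha y^{2\alpha}.
\end{equation}

Suppose that $y\le1$. Lemma~\ref{lem:calculus}\,ii) and~\eqref{eq:short} bound the numerator by $cL^3\ell y$ if $k=0$, and by $cL^3\ell^\alpha y^{1/2+\alpha}$ if $k\ge1$ and $\eta\ge H$. If $k\ge1$ and $\eta<H$, we must add~\eqref{eq:second}, but in that case $\eta\le\alpha$. The claim holds in all three cases.

Suppose that $y>1$. Since $\ell\le1/y$ and $1-\theta_0=\theta_0+H\le\eta+\alpha$, we have $\varphi(t-s)\le2y^{1-\theta_0}\le2y^{\eta+\alpha}$, and we use~\eqref{eq:long2}. If $k\ge1$ and $\eta\ge H$, we must add~\eqref{eq:second}, but in that case $2\alpha\le\eta+\alpha$.

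Therefore $\rho_\eta(I;J)\le c\mathcal N\ell^{\alpha_k-\eta-\alpha}$, and ii) follows from~\eqref{eq:scales}.
\end{proof}

\subsection{Proof of the a priori bounds and of compactness}\label{sec:proof-apriori}

We first check that the averaging estimate applies to solutions.

\begin{lemma}\label{lem:regular}
Let $\theta\in\{\theta_0,\vartheta\}$, and let $X$ be an adapted enhanced path with $X'=\sigma(X)$. If $\Gamma\le K$ on $[a,\tau)$ and $\rho_\theta(X;J)\le K$, then $X$ is $(\theta,c)$-regular on $J$.
\end{lemma}

\begin{proof}
We have $|X_{st}|\le c|t-s|^\alpha$. If $\theta<H$, it suffices to note that $\alpha\min\{\gamma,1\}\ge\theta$. If $\theta\ge H$, then $\gamma\in(1,2)$ and $|r^X_{st}|\le c|t-s|^{2\alpha}$. Taylor's formula gives $|X^{(j)}_{st}-X^{(ij)}_sB^i_{st}|\le c|t-s|^{\gamma\alpha}$, and we also have $|X''_{st}|\le c|t-s|^{(\gamma-1)\alpha}$. We conclude because $\gamma\alpha\ge\theta$.
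\end{proof}

The adapted process $t\mapsto\rho_\theta(X;[a,t])$ is nondecreasing and left-continuous. The first time at which it or $\Gamma$ exceeds $K$ is therefore a stopping time for which the hypotheses of Lemma~\ref{lem:regular} hold. All such times are capped at $1$.

\begin{proof}[Proof of Proposition~\ref{prop:apriori}]
Suppose that the hypotheses of Lemma~\ref{lem:regular} hold with $\theta=\theta_0$ on $J=[a,\tau]$. Let $\eta=\theta_0+\eps$; if $\vartheta=\frac12$, we also allow $\eta=\frac12$. We combine Proposition~\ref{prop:avg} with~\eqref{eq:blocks}. Since $z_\lambda\le\lambda$ and $(\eta-\vartheta)/H+15\eps\le\kappa/2$, we get
\begin{equation}\label{eq:summable}
\|\rho_\eta(I^\lambda;J)\|_p\le c\lambda^{-\kappa/2},\qquad\text{and, if }a=0,\qquad\big\|\|I^\lambda\|_{1,J}\big\|_p\le c\lambda^{-\kappa/2}.
\end{equation}
Take $a=0$ and let $K\to\infty$. By Definition~\ref{def:sol}\,a), the series in~\eqref{eq:series} converges absolutely in $\cE([0,1])$ almost surely. Its sum is identified by Definition~\ref{def:sol}\,b) and by $\sum_\lambda\Pi_\lambda\sigma=\sigma$. When $\eta\ge H$ we have $\gamma>1$, and so $\sum_\lambda(I^\lambda)''=X''$. The control contributes at most $c$ to $\rho_\eta$. Hence, for every interval $J$ as above,
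\begin{equation}\label{eq:gain}
\|\rho_\eta(X;J)\|_p\le c .
\end{equation}

In view of~\eqref{eq:summable} and~\eqref{eq:gain}, it remains to show that $\rho_{\theta_0}(X)$ is bounded in probability, uniformly over the solutions considered. Fix $K$, a number $h\le\frac12$ with $1/h$ an integer, and $a\in\{0,h,\dots,1-2h\}$. Condition a) also holds for larger values of $\alpha$, so $t\mapsto\rho_{\theta_0}(X;[a,t])$ is continuous and starts from zero. Let $\tau$ be the first time after $a$ at which it reaches $1$ or $\Gamma$ exceeds $K$. On the event $\{\Gamma^*\le K,\ \rho_{\theta_0}(X;[a,a+2h])>1\}$,
\[
1=\rho_{\theta_0}(X;[a,\tau])\le(2h)^\eps\rho_{\theta_0+\eps}(X;[a,\tau]).
\]
By~\eqref{eq:gain}, this event has probability at most $ch^{p\eps}=ch^8$.

Thus, outside an event of probability at most $\P(\Gamma^*>K)+ch^7$, we have $\Gamma^*\le K$ and $\rho_{\theta_0}\le1$ on every interval of length $h$. Summing over such intervals bounds $X_{st}$ and $\int_s^tX\dd B-X_sB_{st}$ for all $s,t$. Hence $\rho_{\theta_0}(X)$ is at most a constant depending on $K$ and $h$. Choosing first $K$ large and then $h$ small finishes the proof.
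\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:compact}]
By Proposition~\ref{prop:apriori}, the $\alpha$-H\"older norms of $X^n$ and $\int_0^\cdot X^n\dd B$ are bounded in probability. Consequently the laws of
\[
\Big(W,\ \bB,\ \|\bB\|_{[0,1]},\ X^n,\ \int_0^\cdot X^n\dd B,\ \rho_{\theta_0+\eps}(X^n)\Big)
\]
are tight, where paths carry the topology of locally uniform convergence. Take a convergent subsequence and realize it, by Skorokhod's theorem, as an almost surely convergent sequence.

The law of the first three entries does not depend on $n$. In the limit, $\bB$ is therefore still the lift of the fBm built from $W$. The increments of $W$ after $t$ are independent of the history of $(W,X^n,\int X^n\dd B)$ up to $t$, and this property passes to the limit. The augmented filtration of the limiting processes thus defines a setup.

By interpolation $\sigma^n\to\sigma$ uniformly, and the same holds for the gradients if $\gamma>1$. With $X'=\sigma(X)$, the limit is an enhanced path with $\rho_{\theta_0+\eps}(X)<\infty$. This implies Definition~\ref{def:sol}\,a), because $\eps+\alpha\ge H$ and $\eps+2\alpha\ge2H$.

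To check b), fix $\Lambda$. We have $S_\Lambda\sigma^n_k\to S_\Lambda\sigma_k$ in $C^3_b$, and the norms of $X^n$ in $\cE$ are almost surely bounded. By Lemma~\ref{lem:calculus}\,i), the integrals of $S_\Lambda\sigma^n_k(X^n)$ and $B^jS_\Lambda\sigma^n_k(X^n)$ against $B^k$ are approximated, uniformly in $n$, by the Riemann sums associated with~\eqref{eq:chain}. Each such sum converges as $n\to\infty$. Hence these integrals converge uniformly to the corresponding integrals for $X$. For $k=0$ the same conclusion is immediate. By~\eqref{eq:parts}, we may pass to the limit in the difference appearing in b). This difference tends to zero in probability as $\Lambda\to\infty$, uniformly in $n$, by Proposition~\ref{prop:apriori}. So b) holds for $X$.
\end{proof}

\subsection{Proof of the coupling estimate}\label{sec:proof-coupling}

\begin{proof}[Proof of Proposition~\ref{prop:coupling}]
Here $\vartheta=\theta_0$. We take $\Lambda$ so large that $S_\Lambda\sigma$ is elliptic with constant $c_\sigma/2$, and we set
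\[
T=\Lambda^{-1},\qquad t_i=iT,\qquad\zeta=T\Lambda^{-\kappa/4}.
\]
We construct $Y=Y^\Lambda$ and $Z=X-Y$ on the successive intervals $[t_i,t_{i+1})$ by solving the classical rough equation
\begin{equation}\label{eq:Y}
\mathrm{d}Y_t=\sum_{k=0}^dS_\Lambda\sigma_k(Y_t)\dd B^k_t+u_t\dd t,\qquad Y_0=x,\qquad u_t=T^{-1}Z_{t_i}\one_{\{|Z_{t_i}|\le\zeta\}} .
\end{equation}
During each step, the control removes the error present at its beginning. We have $|u|\le\Lambda^{-\kappa/4}$, so Proposition~\ref{prop:apriori} applies to $Y$, uniformly in $\Lambda$.

\emph{Step 1: one time step.} Fix $K$ and define
\[
\tau=1\wedge\inf\big\{t:\ \max\{\Gamma_t,\rho_\vartheta(X;[0,t]),\rho_\vartheta(Y;[0,t])\}>K\ \text{ or }\ |Z_t|\ge\zeta\big\}.
\]
Let $J_i=[t_i,t_{i+1}\wedge\tau]$. Up to time $\tau$,
\begin{equation}\label{eq:close}
|Z'|=|\sigma(X)-S_\Lambda\sigma(Y)|\le c\big(\Lambda^{-\gamma}+\zeta^{\min\{\gamma,1\}}\big),
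\end{equation}
with $c$ independent of $K$. For large $\Lambda$, the matrices $Y'+wZ'$ with $w\in[0,1]$ are therefore uniformly elliptic. The other conditions for regularity are preserved by convex combinations. By Lemma~\ref{lem:regular}, all the paths $Y+wZ$ are $(\vartheta,c)$-regular on $J_i$.

On $\{\tau>t_i\}$ the indicator in~\eqref{eq:Y} equals one. By~\eqref{eq:series} and the fundamental theorem of calculus, $Z=Z^0+R$ in $\cE(J_i)$, where
\begin{align*}
Z^0_t&=\Big(1-\frac{t-t_i}T\Big)Z_{t_i},\\
R&=\sum_{k=0}^d\sum_{\lambda\le\Lambda}\int_0^1\Big(\int_{t_i}^\cdot\nabla\Pi_\lambda\sigma_k(Y+wZ)\,Z\dd B^k\Big)\mathrm{d}w+\sum_{k=0}^d\sum_{\lambda>\Lambda}\int_{t_i}^\cdot\Pi_\lambda\sigma_k(X)\dd B^k .
\end{align*}
Lemma~\ref{lem:calculus} gives $\|Z^0\|_{T,J_i}\le c_0|Z_{t_i}|$ for a constant $c_0\ge1$. Define
\[
e_i=\|Z_{t_i}\one_{\{\tau>t_i\}}\|_p,\qquad y_i=\big\|\|R\|_{T,J_i}\big\|_p .
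\]
These numbers are finite by the definition of $\tau$. Proposition~\ref{prop:avg}\,i) with $\theta=\vartheta$ and~\eqref{eq:blocks} yield
\begin{equation}\label{eq:onestep}
y_i\le A_\Lambda(c_0e_i+y_i)+D_\Lambda,
\end{equation}
where
\[
A_\Lambda=c\sum_{\lambda\le\Lambda}\lambda^{-\kappa/2}(z_\lambda^{1/4}+z_\lambda),\qquad D_\Lambda=c\sum_{\lambda>\Lambda}\lambda^{-1-\kappa/2}(z_\lambda^{1/4}+z_\lambda).
\]
As soon as $A_\Lambda\le1/(4c_0)$, it follows that
\begin{equation}\label{eq:absorb}
y_i\le\tfrac13e_i+\tfrac43D_\Lambda .
\end{equation}

\emph{Step 2: iteration.} Since $1-2\theta_0=H$, we have $z_\lambda=\lambda/\Lambda$. Summing the geometric series gives
\[
A_\Lambda\le c\Lambda^{-\kappa/2},\qquad D_\Lambda\le cT\Lambda^{-\kappa/2}.
\]
Hence~\eqref{eq:absorb} holds for large $\Lambda$. Because $Z^0_{t_{i+1}}=0$, we have $e_{i+1}\le y_i$. Starting from $e_0=0$, induction gives $e_i,y_i\le2D_\Lambda$ for all $i$. Thus $\|\sup_{J_i}|Z|\|_p\le4D_\Lambda$, and
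\[
\P\Big(\sup_{[0,\tau]}|Z|\ge\zeta\Big)\le\Lambda\,(4D_\Lambda/\zeta)^p\le c\Lambda^{1-p\kappa/4}\longrightarrow0 .
\]
By the definition of $\tau$,
\[
\limsup_{\Lambda\to\infty}\P\Big(\sup_{[0,1]}|Z|\ge\zeta\Big)\le\limsup_{\Lambda\to\infty}\P\big(\max\{\Gamma^*,\rho_\vartheta(X),\rho_\vartheta(Y^\Lambda)\}>K\big).
\]
The left-hand side does not depend on $K$, and the right-hand side tends to zero as $K\to\infty$ by Proposition~\ref{prop:apriori}. Therefore $Y^\Lambda\to X$ uniformly in probability.

\emph{Step 3: removal of the control.} Define
\[
h_t=\int_0^t(S_\Lambda\sigma(Y_s))^+u_s\dd s,\qquad\widetilde B^\Lambda=B+h .
\]
We have $|\dot h|\le c\Lambda^{-\kappa/4}$, so $\widetilde B^\Lambda\to B$ uniformly. Since $u\dd t=S_\Lambda\sigma(Y)\dd h$, fact~\ref{F:rde} shows that $Y$ is the classical solution with coefficients $(S_\Lambda b,S_\Lambda\sigma)$ driven by the lift of $\widetilde B^\Lambda$.

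The integral $\int_s^t(t-r)^{H-1/2}(r-s)^{-H-1/2}\dd r$ is a finite constant. For a suitable $c''$ depending only on $H$, the adapted process
\[
g_t=c''\int_0^t(t-s)^{-H-1/2}\,\dot h_s\dd s
\]
therefore satisfies $h_t=c_H\int_0^t(t-r)^{H-1/2}g_r\dd r$. Since $H<\frac12$, we also have $|g|\le c\Lambda^{-\kappa/4}$. Let
\[
\frac{\mathrm{d}\widetilde\P}{\mathrm{d}\P}=\exp\Big(-\int_0^1g\cdot\mathrm{d}W-\frac12\int_0^1|g|^2\dd t\Big).
\]
The measures $\widetilde\P$ and $\P$ are equivalent and agree on $\cF_0$. By Girsanov's theorem, $\widetilde B^\Lambda$ is an fBm under $\widetilde\P$. Hence the law of $(Y^\Lambda,\widetilde B^\Lambda)$ under $\widetilde\P$ is that of $(X^\Lambda,B)$. Finally, the bound on $g$ gives $\|\mathrm{d}\widetilde\P/\mathrm{d}\P-1\|_2\le c\Lambda^{-\kappa/4}$, which proves the total variation estimate.
\end{proof}

\subsection{Proof of strong well-posedness}\label{sec:proof-strong}

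\begin{proof}[Proof of Theorem~\ref{thm:strong}]
Let $X$ be any weak solution; one exists by Theorem~\ref{thm:weak}. We repeat Step 1 of the previous proof with $\vartheta=\frac12$ and $u=0$, so that $Y=X^\Lambda$ and $Z^0=Z_{t_i}$. We take for $\zeta$ a constant so small that~\eqref{eq:close} ensures ellipticity for large $\Lambda$.

Now $z_\lambda=T$, and~\eqref{eq:onestep} holds with $A_\Lambda\le cT^{1/4}$ and $D_\Lambda\le c\Lambda^{-1}$. Choose $T$, depending on $K$ but not on $\Lambda$, such that $1/T$ is an integer and $A_\Lambda\le1/(4c_0)$. By~\eqref{eq:absorb},
\[
e_{i+1}\le e_i+y_i\le2e_i+2D_\Lambda .
\]
There are $1/T$ steps, so $\|\|Z\|_{T,J_i}\|_p\le c\Lambda^{-1}$ for all $i$. In particular, the probability that $|Z|$ reaches $\zeta$ on $[0,\tau]$ tends to zero. Proposition~\ref{prop:apriori} then gives $\lim_{K\to\infty}\limsup_{\Lambda\to\infty}\P(\tau<1)=0$.

It follows that $\Lambda\sup|X-X^\Lambda|$ is bounded in probability, and that $\int X^\Lambda\dd B\to\int X\dd B$ uniformly in probability. Thus the enhanced path $X$ is determined by $B$ and is adapted to its augmented filtration. The convergence in probability of $X^\Lambda$ and of its integrals depends only on the law of $\bB$, so it takes place on every setup. The limit has the same joint law with $\bB$ as $X$, and is therefore a solution.
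\end{proof}

\appendix
\section{Appendix}

\subsection{Auxiliary results on enhanced paths}

The next lemma is deterministic. It uses only Chen's relation, the shuffle identities and the H\"older bounds on $\bB$. We write $C$ for quantities bounded by a constant times a fixed power of $1+\|\bB\|_J$.

\begin{lemma}\label{lem:calculus}
Let $J$ have left endpoint $a$ and length at most $2\delta$, and let $Y,Z\in\cE(J)$.
\begin{enumerate}[label=\roman*)]
\item For $g\in C^3_b$, there is a unique enhanced path $g(Y)$ with derivative $\nabla g(Y)Y'$ that satisfies~\eqref{eq:chain}. We have
\[
\|g(Y)\|_\delta\le C\|g\|_{C^3_b}(1+\|Y\|_\delta)^3,\qquad\|YZ\|_\delta\le C\|Y\|_\delta\|Z\|_\delta .
\]
For $\delta=1$, the error term in~\eqref{eq:chain} is at most $|t-s|^{1/2+2\alpha}$ times the corresponding right-hand side. The map $g\mapsto g(Y)$ is linear and compatible with the composition of functions.
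\item Formula~\eqref{eq:parts} defines an enhanced path $I=\int_a^\cdot Z\dd B^k$ with $\|I\|_\delta\le C\delta^{\alpha_k}\|Z\|_\delta$. For $k\ge1$,
\[
|r^I_{st}-Z^{(i)}_sB^{ik}_{st}|+|t-s|^{-\alpha}|Q^{I,j}_{st}-Z^{(i)}_sB^{ikj}_{st}|\le C\delta^{-1/2}|t-s|^{1/2+\alpha}\|Z\|_\delta .
\]
For $k=0$, we have $|r^I_{st}|+|t-s|^{-\alpha}|Q^I_{st}|\le C|t-s|\sup|Z|$.
\end{enumerate}
\end{lemma}

By i), identities between smooth functions, such as Taylor's formula with integral remainder, hold as identities between enhanced paths.

\begin{proof}
Divide time by $\delta$, divide $B$ and the integrals against $B$ by $\delta^\alpha$, and multiply the derivatives $Y',Z'$ by $\delta^\alpha$. This leaves $\|\bB\|$ unchanged and reduces the proof to $\delta=1$ and $|J|\le2$. Note that $|Y_{st}|\le C\|Y\|_1|t-s|^\alpha$.

i) Put $F=g(Y)$, $F'=\nabla g(Y)Y'$ and $G^{ij}=\nabla^2g(Y)(Y^{(i)},Y^{(j)})$. Since $2\alpha>\frac12$, the paths $F'$ and $G$ are $(\frac12-\alpha)$-H\"older, and $r^F$ has order $\frac12$. Consider
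\[
\Xi_{st}=F_sB^k_{st}+F^{(i)}_sB^{ik}_{st}+\nabla g(Y_s)Q^{Y,k}_{st}+G^{ij}_sB^{ijk}_{st}.
\]
For $s<v<t$, Chen's relation gives $Q^{Y,k}_{st}-Q^{Y,k}_{sv}-Q^{Y,k}_{vt}=r^Y_{sv}B^k_{vt}+Y^{(j)}_{sv}B^{jk}_{vt}$, and therefore
\begin{align*}
\Xi_{sv}+\Xi_{vt}-\Xi_{st}={}&\big(F_{sv}-\nabla g(Y_s)Y_{sv}-G^{ij}_sB^{ij}_{sv}\big)B^k_{vt}\\
&+\big((\nabla g(Y))_{sv}Y^{(j)}_v-G^{ij}_sB^i_{sv}\big)B^{jk}_{vt}\\
&+(\nabla g(Y))_{sv}Q^{Y,k}_{vt}+G^{ij}_{sv}B^{ijk}_{vt}.
\end{align*}
By the shuffle identity, $G^{ij}_sB^{ij}_{sv}=\frac12\nabla^2g(Y_s)(Y'_sB_{sv})^{\otimes2}$. Taylor's formula and the identity $Y_{sv}=Y'_sB_{sv}+r^Y_{sv}$ show that the first bracket has order $\frac12+\alpha$. The second bracket equals
\[
\big((\nabla g(Y))_{sv}-\nabla^2g(Y_s)Y'_sB_{sv}\big)Y^{(j)}_s+(\nabla g(Y))_{sv}Y^{(j)}_{sv},
\]
which has order $\frac12$. Each of the four terms is thus at most $C\|g\|_{C^3_b}(1+\|Y\|_1)^3|t-s|^{1/2+2\alpha}$.

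Since $\frac12+2\alpha>1$, the sewing lemma~\ref{F:sewing} defines $\int F\dd B^k$ and gives the stated bounds. Uniqueness holds because an additive function that is uniformly $o(|t-s|)$ vanishes. Linearity and compatibility with composition follow from uniqueness and the second-order chain rule. Only the values of $g$ near the range of $Y$ matter, so $g$ may be any smooth function. The product estimate follows from the case $\|Y\|_1=\|Z\|_1=1$ by bilinearity.

ii) The last expression in~\eqref{eq:parts} equals $I_tB^j_t-I_sB^j_s-\int_s^tB^jZ\dd B^k$, so it is additive. The case $k=0$ is immediate. For $k\ge1$ we have $r^I_{st}=Z^{(i)}_sB^{ik}_{st}+Q^{Z,k}_{st}$. Up to errors bounded by $C\|Z\|_1|t-s|^{1/2+2\alpha}$,
\[
I_{st}B^j_{st}=Z_sB^k_{st}B^j_{st}+Z^{(i)}_sB^{ik}_{st}B^j_{st},\qquad
\int_s^tB^j_{sr}Z_r\dd B^k_r=Z_sB^{jk}_{st}+Z^{(i)}_s(B^{jik}_{st}+B^{ijk}_{st}).
\]
The second formula is~\eqref{eq:chain} for the product $B^j_{s\cdot}Z$. We subtract it from the first and use the identities $B^kB^j=B^{kj}+B^{jk}$ and $B^{ik}B^j=B^{jik}+B^{ijk}+B^{ikj}$. This gives the estimate for $Q^I$, and the bound on $\|I\|_1$ follows.
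\end{proof}

\subsection{Elements of rough path theory and Fourier analysis}\label{app:standard}

We use the following standard results.

\begin{enumerate}[label=(F\arabic*)]
\item\label{F:lift} As the mesh tends to zero, the iterated integrals of order at most three of the piecewise linear interpolations of $B$ converge in probability, in the $\alpha$-H\"older rough path metric, for every $\alpha\in(\frac14,H)$. The limit $\bB$ satisfies Chen's relation and the shuffle identities, and $\|\bB\|_{[0,1]}$ has moments of all orders. See~\cite{CQ} and~\cite[Chapter 15]{FV}.

\item\label{F:rde} For coefficients in $C^\infty_b$, equation~\eqref{eq:main} has a unique rough solution, which is a continuous and non-anticipating function of $\bB$. If $h$ is a Lipschitz path, possibly random, the procedure in~\ref{F:lift} applied to $B+h$ gives the translate of $\bB$ by $h$. The equation driven by this translate is the equation driven by $\bB$ with the additional term $\sigma(X)\dd h$. See~\cite[Chapters 9--12 and 15]{FV}.

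\item\label{F:sewing} Let $\Xi$ be continuous, and suppose that $|\Xi_{st}-\Xi_{sv}-\Xi_{vt}|\le M|t-s|^e$ for $s\le v\le t$, with $e>1$. Then the Riemann sums of $\Xi$ converge to a continuous additive function that differs from $\Xi_{st}$ by at most $c_eM|t-s|^e$. See~\cite{Gub} and~\cite[Lemma 4.2]{FH}.

\item\label{F:bernstein} If $f$ has frequency $\lambda$, then $\|\nabla^nf\|_\infty\le c_n\lambda^n\|f\|_\infty$. If also $\lambda\ge2$, then for every $N$ we can write $f=\Delta^Ng$ with $\|\nabla^ng\|_\infty\le c_{n,N}\lambda^{n-2N}\|f\|_\infty$. See~\cite[Lemmas 2.1 and 2.2]{BCD}.
\end{enumerate}

Finally, we check that classical solutions satisfy Definition~\ref{def:sol}. Enhance the solution in~\ref{F:rde} by $X'=\sigma(X)$ and its usual rough integral, and write $\Sigma^{ij}=\nabla\sigma_j\,\sigma_i$. For every $\alpha\in(\frac14,H)$, the local expansion of the rough integral gives
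\[
r^X_{st}=\Sigma^{ij}(X_s)B^{ij}_{st}+O(|t-s|^{\min\{1,3\alpha\}}),\qquad
Q^{X,k}_{st}=\Sigma^{ij}(X_s)B^{ijk}_{st}+O(|t-s|^{\alpha+\min\{1,3\alpha\}}).
\]
This implies condition a). By~\eqref{eq:chain}, the integrals of smooth functions of $X$ are the usual rough integrals. The two sides of the equation have the same path and the same derivative. By Lemma~\ref{lem:calculus}\,ii), they also have the same $Q$ up to $o(|t-s|)$, so they coincide as enhanced paths. Condition b) follows from the convergence $S_\Lambda\sigma_k\to\sigma_k$ in $C^3_b$. The same argument applies with a piecewise constant control.

\begin{thebibliography}{99}

\bibitem{APS} C. Amorino, A. Puel and R. Shevchenko. Parameter estimation for discretely observed rough fractional interacting particle systems. arXiv:2611.24287, 2026.

\bibitem{ART} L. Anzeletti, A. Richard and E. Tanr\'e. Regularisation by fractional noise for one-dimensional differential equations with distributional drift. \emph{Electron. J. Probab.} 28, 2023.

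\bibitem{BCD} H. Bahouri, J.-Y. Chemin and R. Danchin. \emph{Fourier Analysis and Nonlinear Partial Differential Equations}. Springer, 2011.

\bibitem{BC} R. F. Bass and Z.-Q. Chen. Stochastic differential equations for Dirichlet processes. \emph{Probab. Theory Related Fields} 121, 2001.

\bibitem{BLM} O. Butkovsky, K. L\^e and T. Matsuda. Strong well-posedness and path-by-path uniqueness for fractional SDEs with integrable drifts. arXiv:2611.16344, 2026.

\bibitem{BM} O. Butkovsky and L. Mytnik. Weak uniqueness for singular stochastic equations. arXiv:2405.13780.

\bibitem{CD} R. Catellier and R. Duboscq. Regularization by noise for rough differential equations driven by Gaussian rough paths. arXiv:2207.04251.

\bibitem{CG} R. Catellier and M. Gubinelli. Averaging along irregular curves and regularisation of ODEs. \emph{Stochastic Process. Appl.} 126, 2016.

\bibitem{CQ} L. Coutin and Z. Qian. Stochastic analysis, rough path analysis and fractional Brownian motions. \emph{Probab. Theory Related Fields} 122, 2002.

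\bibitem{DG} K. Dareiotis and M. Gerencs\'er. Path-by-path regularisation through multiplicative noise in rough, Young, and ordinary differential equations. \emph{Ann. Probab.} 52, 2024.

\bibitem{DGLL} K. Dareiotis, M. Gerencs\'er, K. L\^e and C. Ling. Regularisation by Gaussian rough path lifts of fractional Brownian motions. arXiv:2412.01645.

\bibitem{DHL} K. Dareiotis, E. M. Haress and K. L\^e. Regularising flows and singular fractional SDEs with superlinear dissipation. arXiv:2610.23113, 2026.

\bibitem{Davie} A. M. Davie. Differential equations driven by rough paths: an approach via discrete approximation. arXiv:0710.0772.

\bibitem{FH} P. K. Friz and M. Hairer. \emph{A Course on Rough Paths}. Second edition, Springer, 2020.

\bibitem{FV} P. K. Friz and N. B. Victoir. \emph{Multidimensional Stochastic Processes as Rough Paths}. Cambridge University Press, 2010.

\bibitem{GG} L. Galeati and M. Gerencs\'er. Solution theory of fractional SDEs in complete subcritical regimes. \emph{Forum Math. Sigma} 13, 2025.

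\bibitem{Ger} M. Gerencs\'er. Regularisation by regular noise. \emph{Stoch. Partial Differ. Equ. Anal. Comput.} 11, 2023.

\bibitem{Gub} M. Gubinelli. Controlling rough paths. \emph{J. Funct. Anal.} 216, 2004.

\bibitem{KS} A. Kulik and M. Scheutzow. Well-posedness, stability and sensitivities for stochastic delay equations: a generalized coupling approach. \emph{Ann. Probab.} 48, 2020.

\bibitem{Le} K. L\^e. A stochastic sewing lemma and applications. \emph{Electron. J. Probab.} 25, 2020.

\bibitem{Lyons} T. Lyons. Differential equations driven by rough signals. \emph{Rev. Mat. Iberoamericana} 14, 1998.

\bibitem{MM} T. Matsuda and A. Mayorcas. Pathwise uniqueness for multiplicative Young and rough differential equations driven by fractional Brownian motion. arXiv:2312.06473.

\bibitem{MP} T. Matsuda and N. Perkowski. An extension of the stochastic sewing lemma and applications to fractional stochastic calculus. arXiv:2206.01686.

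\bibitem{SV} D. W. Stroock and S. R. S. Varadhan. \emph{Multidimensional Diffusion Processes}. Springer, 1979.

\end{thebibliography}
\end{document}
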